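\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Claim}{Claim}

\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cG{\mathcal G}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\cW{\mathcal W}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Int}{int}

\begin{document}
\title{On the finiteness of physical measures\\ away from homoclinic tangencies}
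\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider partially hyperbolic sets with a strong unstable bundle and a center that splits into one-dimensional bundles. In a $C^1$-open and dense set, every $C^2$ diffeomorphism has finitely many hyperbolic SRB measures which describe Lebesgue almost every orbit staying near the set. Together with known structure theorems, this gives the finiteness conjecture of Palis in the $C^1$ topology away from homoclinic tangencies. The main new tool is a deterministic perturbation that imitates random noise and raises a center exponent of all Gibbs $u$-states at once.
\end{abstract}

\tableofcontents

\section{Introduction}

For a uniformly hyperbolic $C^2$ diffeomorphism, the theory of Sinai, Ruelle and Bowen provides finitely many measures that govern the statistics of Lebesgue almost every orbit. Palis \cite{Pal} conjectured that such a finite description holds for a dense set of all diffeomorphisms. We study this conjecture in the space $\Diff^1(M)$, where $M$ is a closed connected manifold of dimension $d$.

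An invariant probability measure is \emph{SRB} if its entropy is positive and equals the integral of the sum of its positive Lyapunov exponents. For $C^2$ diffeomorphisms, such a measure has conditional measures on unstable manifolds equivalent to Lebesgue measure \cite{LY}. A measure is \emph{hyperbolic} if no exponent vanishes. Its \emph{basin} is the set of points $x$ whose empirical measures $\frac1n\sum_{t<n}\delta_{f^tx}$ converge to it, and it is \emph{physical} if the basin has positive volume.

\begin{Definition}
A $C^2$ diffeomorphism has the \emph{Palis property} if Lebesgue almost every point lies in the basin of one of finitely many ergodic measures, each of which is a hyperbolic SRB measure or is carried by a hyperbolic sink.
\end{Definition}

Cao, Mi and Yang \cite[Theorem A]{CMY} proved that every diffeomorphism is a $C^1$ limit of diffeomorphisms with a homoclinic tangency, or of essentially Morse--Smale ones (finitely many sinks attract an open dense set), or of ones with an SRB measure. In the last case one obtains a single measure, which is not known to be hyperbolic or physical. Our main theorem describes almost every orbit.

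\begin{main}\label{A}
There is an open set $\cO\subset\Diff^1(M)$ with the following properties.
\begin{enumerate}
\item Every $C^2$ diffeomorphism in $\cO$ has the Palis property, and the number of measures is locally bounded.
\item Every diffeomorphism in $\cO$ has finitely many quasi-attractors.
\item A $C^1$-generic diffeomorphism belongs to $\cO$, or is accumulated by ones with a homoclinic tangency, or has infinitely many sinks.
\end{enumerate}
\end{main}

A theorem of Crovisier, Pujals and Sambarino states that a generic diffeomorphism away from homoclinic tangencies has finitely many sinks. It is quoted as \cite[Theorem 2.3]{CMY} and is an input of the main theorem of that paper. We know of no published proof, so we use it only in the next corollary.

\begin{maincor}\label{B}
Granting that theorem, $\cO$ contains an open dense subset of the set of diffeomorphisms away from homoclinic tangencies. Hence every element of $\Diff^1(M)$ is a limit of one of the following two classes:
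\begin{itemize}
\item[---] diffeomorphisms with a homoclinic tangency;
\item[---] $C^\infty$ diffeomorphisms with the Palis property.
\end{itemize}
\end{maincor}

A diffeomorphism with the Palis property has an SRB measure or is essentially Morse--Smale, so Corollary~\ref{B} contains \cite[Theorem A]{CMY}.

Write $E\oplus_\succ F$ when $E$ dominates $F$. The theorem behind these statements concerns compact invariant sets with a splitting
\begin{equation}\label{split}
TM|_\Lambda=E^u\oplus_\succ E^c_1\oplus_\succ\cdots\oplus_\succ E^c_k\oplus_\succ E^s,\qquad \dim E^c_i=1,
\end{equation}
where $E^u$ is uniformly expanded and $E^s$ is uniformly contracted. We allow $k=0$ and $E^s=0$.

\begin{main}\label{C}
Let $\Lambda$ be a compact invariant set of $f_0\in\Diff^1(M)$ with a splitting \eqref{split} in which $E^u\ne0$. There are a compact neighborhood $K$ of $\Lambda$, a $C^1$ neighborhood $\cU$ of $f_0$ and an open dense subset of $\cU$ in which every $C^2$ diffeomorphism has finitely many ergodic hyperbolic SRB measures whose basins contain Lebesgue almost every point with forward orbit in $K$. The number of these measures is locally bounded.
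\end{main}

If $\Lambda$ is attracting, the basins cover almost all of a trapping region. The conclusion cannot hold for every $C^2$ diffeomorphism, as the product of an Anosov map with the identity of the circle shows.

For attracting sets as in \eqref{split}, existence of an SRB measure was proved in \cite{CoY} for $k=1$ and in \cite{CMY} for all $k$. The closest results on finiteness are conditional. Cao and Mi \cite{CM} assume that all Gibbs $u$-states are hyperbolic. Burguet \cite{Bur}, extending \cite{CYZ,HYY}, assumes that all ergodic SRB measures are hyperbolic. Theorem~\ref{C} makes no assumption on exponents. Generic finiteness was known in particular families: partially hyperbolic surface endomorphisms \cite{Tsu}, skew products with circle fibers \cite{VY}, and perturbations of time-one maps of generic conservative three-dimensional Anosov flows \cite{TZ}. Item 2 of Theorem~\ref{A} bears on Bonatti's finiteness conjecture \cite{Bon}. It was known for a one-dimensional center \cite{CPoS}; see also \cite{CP}.

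We follow \cite{CMY} in treating the center bundles one level at a time. The difficulty is to remove zero exponents. In the conservative case this is done by trading unstable expansion for center expansion \cite{SW,BB,ACW}. In the dissipative case the measures move with the perturbation, and their motion can outweigh the gain. We use a perturbation that oscillates at a small scale according to a fixed random environment. Different points of an unstable disc read different parts of the environment, so the map behaves like a random perturbation for a time of logarithmic length. The idea of following several independent orbits in one environment comes from random walks in random environments \cite{BS}. The other ingredients are variants of known ones: entropy inequalities for typical orbits \cite{CCE,CYZ,HYY}, uniform Pesin blocks \cite{AV,CMY}, and the Hopf argument at hyperbolic times \cite{BV,ABV}.

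We do not prove the whole conjecture of Palis. Diffeomorphisms accumulated by tangencies, density in the $C^r$ topology for $r>1$, and stochastic stability are not treated.

\section{Generic dynamics away from tangencies}

In this section we deduce Theorem~\ref{A} and Corollary~\ref{B} from Theorem~\ref{C}. A \emph{class} is a chain recurrence class, and a \emph{quasi-attractor} is a class with a basis of trapping neighborhoods. The next lemma is a standard consequence of Conley's theory \cite{Con}.

\begin{Lemma}\label{conley}
Choose a neighborhood $U_C$ of each class $C$ of $f$. The chain recurrent set of $f$ is a finite disjoint union of compact invariant sets $R_j$, each contained in some $U_{C_j}$. If $W_j$ are disjoint neighborhoods of the $R_j$ and $g$ is $C^0$-close to $f$, then each $\omega$-limit set of $g$ lies in the interior of one $W_j$.
\end{Lemma}

\begin{Theorem}[\cite{CSY}]\label{csy}
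If $f$ is $C^1$-generic and away from homoclinic tangencies, then each class has a splitting \eqref{split}, possibly with $E^u=0$.
\end{Theorem}

\begin{Lemma}\label{sinks}
If moreover $f$ has finitely many sinks, then each class is a sink or has a splitting \eqref{split} with $E^u\ne0$.
\end{Lemma}

\begin{proof}
Suppose that $C$ is not a sink and that $E^u=0$. Then $k\ge1$. If all ergodic measures on $C$ have a positive exponent along $E^c_1$, this bundle is uniformly expanded and serves as $E^u$. Otherwise some ergodic measure on $C$ has no positive exponent. For generic $f$, it is approximated by periodic orbits, together with its support and its exponents \cite{ABC}. Franks' lemma \cite{Fra} then creates sinks arbitrarily near $C$ by arbitrarily small perturbations. But the closure of the set of sinks varies lower semicontinuously, so it varies continuously at a generic $f$. For $f$ it is a finite set disjoint from $C$, a contradiction.
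\end{proof}

\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{B}]
Let $\cO$ be the union of the open sets in which all $C^2$ diffeomorphisms have the Palis property with a bounded number of measures. Let $f$ be as in Lemma~\ref{sinks}. For a class $C$ that is not a sink, take the neighborhood $K_C$ given by Theorem~\ref{C}. For a sink, take a small trapping neighborhood $K_C$ in its basin. By Lemma~\ref{conley}, there are finitely many classes $C_j$ such that, for $g$ near $f$, every forward orbit eventually stays in one $K_{C_j}$. Intersecting the finitely many open dense sets of Theorem~\ref{C}, we see that $f\in\overline\cO$. Since $\partial\cO$ is nowhere dense, item 3 follows. So does Corollary~\ref{B}, because $C^\infty$ diffeomorphisms are dense.

Let $f\in\cO$, and let $m$ bound the number of measures near $f$. If $f$ had $m+1$ quasi-attractors, a nearby $C^2$ diffeomorphism would have $m+1$ trapping regions with disjoint closures. Each would carry one of its measures, which is impossible.
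\end{proof}

\section{Gibbs states of different levels and traps}\label{levels}

We state three tools and deduce Theorem~\ref{C} from them. Their proofs occupy the next three sections.

Fix $f_0$ and $\Lambda$ as in Theorem~\ref{C}. Choose an adapted metric \cite{Gou} and embed $M$ isometrically in some $\RR^D$. Take a small open neighborhood $U$ of $\Lambda$, a compact neighborhood $K\subset U$, and a small neighborhood $\cU$ of $f_0$. For $g\in\cU$, the set $\Lambda_g=\bigcap_{n\in\ZZ}g^n(K)$ has a splitting \eqref{split} that depends continuously on the point and on $g$. For $0\le i\le k$ put
\[
F_i=E^u\oplus E^c_1\oplus\cdots\oplus E^c_i,\qquad H_i=E^c_{i+1}\oplus\cdots\oplus E^c_k\oplus E^s .
\]
On $\overline U$ there are continuous closed cone fields $\cC_i$ around $F_i$, transverse to $H_i$ and strictly invariant under all $g\in\cU$. There is $\sigma>1$ such that $Dg$ expands $\cC_0$, and contracts $E^s$, by a factor at least $\sigma$. On $\Lambda_g$ define
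\[
\phi^g_0=\log\sigma,\qquad \phi^g_i=\log\|Dg|_{E^c_i}\|\quad(1\le i\le k),\qquad \phi^g_{k+1}=-\log\sigma,
\]
and let $\lambda_i(g,\mu)=\int\phi_i^g\,d\mu$. This is continuous in $(g,\mu)$.

A \emph{Gibbs $u$-state} of a $C^2$ diffeomorphism $g$ is an invariant measure on $\Lambda_g$ whose conditional measures on strong unstable leaves are absolutely continuous. The densities are then given by the usual infinite product of Jacobians, and the support is a union of leaves \cite[Chapter 11]{BDV}. Every SRB measure on $\Lambda_g$ is a Gibbs $u$-state, by absolute continuity of the strong unstable subfoliation; see \cite[Appendix A]{CMY}.

The first tool is a substitute for Gibbs $F_i$-states that behaves well in the $C^1$ topology.

\begin{Proposition}\label{gamma}
For $0\le i\le k$ and $g\in\cU$ there is a set $\Gamma_i(g)$ of invariant measures on $\Lambda_g$ with the following properties.
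\begin{enumerate}
\item If $g_n\to g$ in the $C^1$ topology, $\mu_n\in\Gamma_i(g_n)$ and $\mu_n\to\mu$, then $\mu\in\Gamma_i(g)$.
\item For Lebesgue almost every $x$ with forward orbit in $K$, all limits of the empirical measures of $x$ belong to $\Gamma_i(g)$.
\item Every $\mu\in\Gamma_i(g)$ satisfies $h_\mu(g)\ge\int\log|\det Dg|_{F_i}|\,d\mu$.
\item If $\mu\in\Gamma_i(g)$ and almost every ergodic component of $\mu$ has $\lambda_i>0$, then almost every ergodic component belongs to $\Gamma_i(g)$.
\end{enumerate}
\end{Proposition}

Item 3 and Ruelle's inequality give the following criterion:
\begin{equation}\label{srb}
\text{an ergodic }\nu\in\Gamma_i(g)\text{ with }\lambda_i(g,\nu)>0\ge\lambda_{i+1}(g,\nu)\text{ is an SRB measure.}
\end{equation}

The second tool is the perturbation.

\begin{Theorem}\label{shift}
Let $f\in\cU$ and $0\le i<k$. There are $A,s_0>0$ such that, for every smooth function $s:M\to[0,s_0]$, there are $C^\infty$ diffeomorphisms $g_n\in\cU$ with the following properties.
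\begin{enumerate}
\item $g_n\to f$ uniformly, and $\|Dg_n(x)-Df(x)\|\le As(x)+o(1)$ uniformly in $x$.
\item If, along a subsequence, $\nu_n$ is a Gibbs $u$-state of $g_n$ and $\nu_n\to\mu$, then $\mu\in\Gamma_l(f)$ for all $l$, and
\[
\liminf\lambda_{i+1}(g_n,\nu_n)\ge\lambda_{i+1}(f,\mu)+\frac15\int s^2\,d\mu .
\]
\end{enumerate}
\end{Theorem}

The third tool isolates measures with a negative exponent. For a continuous $\varphi:M\to\RR$ and $L>0$, define
\[
S^g_m\varphi(x)=\sum_{t=1}^m\varphi(g^{-t}x),\qquad \cB(g,\varphi,L)=\{x:\ S^g_m\varphi(x)>-L\ \text{ for all }m\ge1\}.
\]

\begin{Definition}
A \emph{trap} is a triple $T=(V,\varphi,L)$ with $V\subset M$ open.
\begin{itemize}
\item A $g$-invariant measure \emph{meets} $T$ if it gives positive mass to $V\cap\cB(g,\varphi,L)$. Otherwise it \emph{avoids} $T$.
\item A point $x$ is \emph{caught} by $T$ if, for infinitely many $n$, one has $g^nx\in V$ and $S^g_m\varphi(g^nx)>-L$ for all $1\le m\le n$.
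\item $T$ is \emph{effective} for a $C^2$ diffeomorphism $g$ if the set of caught points with forward orbit in $K$ is Lebesgue null, or is contained up to a null set in the basin of one ergodic hyperbolic SRB measure.
\end{itemize}
\end{Definition}

\begin{Lemma}\label{block}
Let $\mu$ be $f$-invariant and meet $T=(V,\varphi,L)$. Assume that, for some $\theta>0$, almost every ergodic component of $\mu$ gives $\varphi$ an integral larger than $\theta$.
\begin{enumerate}
\item If $g_n\to f$ uniformly, $\nu_n$ is $g_n$-invariant and $\nu_n\to\mu$, then $\nu_n$ meets $T$ for large $n$.
\item If $\mu$ is a limit of the empirical measures of $x$ under $f$, then $x$ is caught by $T$.
\end{enumerate}
\end{Lemma}

An ergodic measure $\mu$ on $\Lambda_f$ is \emph{persistent of level $i$} if $\lambda_i(f,\mu)>0>\lambda_{i+1}(f,\mu)$ and the $C^2$ diffeomorphisms $g$ near $f$ have ergodic SRB measures $\mu_g$ on $\Lambda_g$ such that $\mu_g\to\mu$ as $g\to f$ in the $C^1$ topology.

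\begin{Proposition}\label{trap}
\begin{enumerate}
\item Let $\mu$ be persistent of level $i$ for $f\in\cU$. Let $\varphi$ be continuous, with $\varphi<\phi_i^f$ on $\Lambda_f$ and $\int\varphi\,d\mu>0$. Then $\mu$ meets a trap $(V,\varphi,L)$ that is effective for all $C^2$ diffeomorphisms $C^1$-close to $f$.
\item For generic $f\in\cU$, each class supports at most one persistent measure of level $i$.
\end{enumerate}
\end{Proposition}

We now set up an induction on the level.

\begin{Definition}
Let $0\le i\le k+1$. A \emph{system of depth $i$} on an open set $\cV\subset\cU$ consists of a number $\theta>0$, continuous functions $\varphi_0,\dots,\varphi_i$, and finite families $\cT_0,\dots,\cT_{i-1}$ of traps. The traps in $\cT_l$ have the form $(V,\varphi_l,L)$ and are effective for every $C^2$ element of $\cV$. Let $\cA_0(g)$ be the set of all invariant measures on $\Lambda_g$, and put
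\[
\cG_l(g)=\cA_l(g)\cap\Gamma_l(g),\qquad \cA_{l+1}(g)=\{\mu\in\cG_l(g):\ \mu\text{ avoids all traps in }\cT_l\}.
\]
We require, for all $g\in\cV$ and $l\le i$, that
\begin{equation}\label{system}
\varphi_l<\phi_l^g\ \text{ on }\Lambda_g,\qquad \int\varphi_l\,d\mu>\theta\ \text{ for all }\mu\in\cA_l(g).
\end{equation}
\end{Definition}

\begin{Lemma}\label{face}
Take a system of depth $i\le k$ on $\cV$, and define $\cA_{i+1}$ using any finite family $\cT_i$ of traps $(V,\varphi_i,L)$.
\begin{enumerate}
\item Each of the sets $\cA_l(g)$, $l\le i+1$, and $\cG_l(g)$, $l\le i$, contains almost all ergodic components of its elements.
\item Let $g_n,f\in\cV$ with $g_n\to f$ uniformly. If $\nu_n\in\cA_{i+1}(g_n)$ converges to $\mu\in\bigcap_{l\le i}\Gamma_l(f)$, then $\mu\in\cA_{i+1}(f)$.
\end{enumerate}
In particular, $\cA_{i+1}$ and $\cG_i$ have closed graphs over $\cV$ in the $C^1$ topology.
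\end{Lemma}

\begin{proof}
Both items follow by induction on $l$. For item 1, \eqref{system} gives $\lambda_l>0$ on $\cA_l(g)$, so Proposition~\ref{gamma}(4) applies. Avoiding a trap passes to almost every component. For item 2, suppose that $\mu\in\cA_l(f)$. Then $\mu\in\cG_l(f)$, and its components satisfy \eqref{system}. By Lemma~\ref{block}(1), $\mu$ avoids $\cT_l$. The last assertion follows from Proposition~\ref{gamma}(1), taking $\cT_i=\emptyset$ in the case of $\cG_i$.
\end{proof}

\begin{Theorem}\label{step}
A nonempty open set $\cV$ with a system of depth $i\le k$ contains a nonempty open set with a system of depth $i+1$.
\end{Theorem}

\begin{proof}
It suffices to find $g\in\cV$ and a family $\cT_i$, effective for the $C^2$ diffeomorphisms near $g$, such that $\lambda_{i+1}>0$ on $\cA_{i+1}(g)$. Indeed, let $\varphi_{i+1}$ be a continuous extension of $\phi^g_{i+1}$ minus a small positive constant. Since the graph of $\cA_{i+1}$ is closed, \eqref{system} then holds near $g$ after reducing $\theta$.

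The map $\cG_i$ is upper semicontinuous, so it is continuous on a residual set. Fix a continuity point $f\in\cV$ that satisfies Proposition~\ref{trap}(2).

\begin{Claim}
Every ergodic $\mu\in\cG_i(f)$ with $\lambda_{i+1}(f,\mu)<0$ is persistent of level $i$.
\end{Claim}

By continuity there are $\nu_g\in\cG_i(g)$ with $\nu_g\to\mu$ as $g\to f$. Any limit of their ergodic decompositions is a distribution on $f$-invariant measures with barycenter $\mu$. As $\mu$ is ergodic, this limit is the Dirac mass at $\mu$. So we can choose ergodic components $\mu_g\in\cG_i(g)$ that converge to $\mu$. They are SRB by \eqref{srb}, which proves the claim.

\smallskip
\emph{Choice of the amplitudes.} Take $A,s_0$ from Theorem~\ref{shift}, or $A=s_0=1$ if $i=k$. Fix $0<\varepsilon\le s_0$ such that $\varepsilon^2<\log\sigma$ and the $3A\varepsilon$-ball around $f$ lies in $\cV$.

A class $C$ supports at most one measure $\mu_C$ as in the claim. If it supports one, let $T_C=(V_C,\varphi_i,L_C)$ be the trap of Proposition~\ref{trap}(1). If not, let $T_C$ be a trap with $V_C=\emptyset$. Choose $s_C\in(0,\varepsilon]$ such that $T_C$ is effective for all $C^2$ diffeomorphisms in the $3As_C$-ball around $f$.

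A measure of $\cG_i(f)$ that is supported in $C$ and avoids $T_C$ has $\lambda_{i+1}\ge0$. Otherwise it would have $\mu_C$ as a component of positive weight. By compactness and Lemma~\ref{face}, $C$ has a neighborhood $U_C$ such that
\begin{equation}\label{UC}
\mu\in\cG_i(f),\quad \supp\mu\subset U_C,\quad \mu\text{ avoids }T_C\quad\Longrightarrow\quad\lambda_{i+1}(f,\mu)>-s_C^2/10 .
\end{equation}
Take the sets $R_j\subset U_{C_j}$ of Lemma~\ref{conley}.

If $i=k$, the conclusion of \eqref{UC} is impossible. So $\cA_{k+1}(f)$ is empty for $\cT_k=\{T_{C_j}\}_j$, and we may take $g=f$.

Assume that $i<k$. Take disjoint compact neighborhoods $W_j$ of the $R_j$, and a smooth $s:M\to[0,\varepsilon]$ equal to $s_j:=s_{C_j}$ on a neighborhood of $W_j$. Let $g_n$ be given by Theorem~\ref{shift}; it lies in $\cV$ for large $n$. Let $\cT_i$ consist of the traps
\[
T_j=(V_{C_j}\cap\Int W_j,\ \varphi_i,\ L_{C_j}).
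\]

\emph{The traps are effective.} Let $n$ be large and let $g$ be $C^2$ and $C^1$-close to $g_n$. Then $g$ is uniformly close to $f$, and $\|Dg-Df\|\le2As_j$ on a fixed neighborhood of $W_j$. Using a fixed cutoff function, interpolate between $g$ and a smooth approximation of $f$. This gives a $C^2$ diffeomorphism $g'$ in the $3As_j$-ball around $f$ that equals $g$ on $W_j$.

If $x$ is caught by $T_j$ under $g$, then $\omega(x)$ meets $W_j$, so it lies in $\Int W_j$. A tail of the orbit of $x$ is therefore a $g'$-orbit caught by $T_{C_j}$. If the caught points with forward orbit in $K$ have positive volume, almost all of them have empirical measures converging to one ergodic hyperbolic SRB measure of $g'$. That measure is supported in $\Int W_j$, so it is also such a measure for $g$.

\smallskip
\emph{The exponent is positive.} Suppose that, for infinitely many $n$, some $\nu_n\in\cA_{i+1}(g_n)$ has $\lambda_{i+1}(g_n,\nu_n)\le0$. By Lemma~\ref{face} we may take $\nu_n$ ergodic. By \eqref{srb} it is SRB, hence a Gibbs $u$-state. Along a subsequence, the $\nu_n$ are supported in a single $W_j$ and converge to a measure $\mu$, which is supported in $R_j$.

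Theorem~\ref{shift} and Lemma~\ref{face}(2) give $\mu\in\cA_{i+1}(f)$. Thus $\mu$ avoids $T_j$, and hence $T_{C_j}$. By \eqref{UC} and Theorem~\ref{shift},
\[
\liminf\lambda_{i+1}(g_n,\nu_n)\ge -s_j^2/10+s_j^2/5>0,
\]
a contradiction. So $g=g_n$ has the required properties for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Every open subset of $\cU$ has a system of depth $0$, with $\varphi_0=\frac12\log\sigma$. By Theorem~\ref{step}, the union of the open sets with a system of depth $k+1$ is dense in $\cU$. Let $g$ be a $C^2$ element of such a set. Since $\phi^g_{k+1}<0$, condition \eqref{system} forces $\cA_{k+1}(g)=\emptyset$.

For almost every $x$ with forward orbit in $K$, a limit $\mu$ of its empirical measures lies in every $\Gamma_l(g)$. Let $l\le k$ be maximal with $\mu\in\cA_l(g)$. Then $\mu$ meets a trap in $\cT_l$, and $x$ is caught by this trap by Lemma~\ref{block}(2). There are finitely many traps and all are effective, so the theorem follows.
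\end{proof}

\section{Large deviations at each level}

We prove Proposition~\ref{gamma}. Fix $i$, and write $F=F_i$, $H=H_i$ and $\cC=\cC_i$. From now on $C$ denotes a constant.

Fix a small $r>0$. A compact set $X\subset\overline U$ is \emph{flat} if $\diam X\le r$ and $\exp_x^{-1}y\in\cC(x)$ for all $x,y\in X$. We use three properties.
\begin{itemize}
\item A Hausdorff limit of flat sets is flat.
\item If $X$ is flat, $g\in\cU$, and $g(X)\subset\overline U$ has diameter at most $r$, then $g(X)$ is flat. This follows from strict invariance of the cone.
\item A flat subset of a $C^1$ disc of dimension $\dim F$, along which the disc is tangent to $\cC$, has uniformly bounded volume. Indeed, it projects injectively to a ball in the direction of $F$, with Jacobian bounded below.
\end{itemize}
Let $J_N(x)$ be the minimum of $|\det Dg^N(x)|_P|$ over the $\dim F$-dimensional planes $P\subset\cC(x)$. It is supermultiplicative along orbits. On $\Lambda_g$ it differs from $|\det Dg^N|_F|$ by a factor bounded independently of $N$.

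\begin{Definition}
A continuous function $\psi$ is a \emph{test of order $N$} for $g$ if every flat set $X\subset\Lambda_g$ has a finite cover by sets $Y\subset\Lambda_g$ such that $\diam g^t(Y)<r$ for $0\le t\le N$ and
\[
\sum_Y\frac{\sup_Ye^\psi}{\inf_YJ_N}<1 .
\]
We define $\Gamma_i(g)$ as the set of invariant measures $\mu$ on $\Lambda_g$ with $\int\psi\,d\mu\le0$ for every test $\psi$.
\end{Definition}

By separability, countably many tests suffice to define $\Gamma_i(g)$. The sets $g^N(\overline Y\cap X)$ are flat, so they can be covered in turn. This \emph{concatenation} shows that $\sum_{j<m}\psi\circ g^{jN}$ is a test of order $mN$.

\begin{Lemma}\label{LD}
Let $\psi$ be a test of order $N$ for $f$. There are a $C^1$ neighborhood $\cW$ of $f$, a neighborhood $W$ of $\Lambda_f$ and $C>0$ such that $\psi$ is a test for every element of $\cW$, and the following holds. For any sequence $g_t\in\cW$, with orbits $x_{t+1}=g_t(x_t)$, and any $\eta>0$ and $n\ge1$,
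\[
\Leb\Big\{x_0:\ x_0,\dots,x_n\in W,\ \sum_{t<n}\psi(x_t)\ge\eta n\Big\}\le Ce^{-\eta n/N}.
\]
\end{Lemma}

\begin{proof}
The inequalities in the definition are strict. So the sets covering a flat $X\subset\Lambda_f$ can be enlarged to compact sets whose interiors in $M$ cover $X$. The enlarged cover works for all flat sets close to $X$ and all compositions of $N$ maps close to $f$. By compactness, we obtain $\cW$ and a compact $W$ such that these covers exist for all flat subsets of $W$. This gives the first assertion, since $\Lambda_g\subset W$ for $g$ near $f$.

Let $\Delta$ be a small flat disc tangent to $\cC$, and let $\Delta_m$ be the set of its points with $x_0,\dots,x_{mN}\in W$. Concatenation covers $\Delta_m$ by sets $Y$ whose images at time $mN$ are flat. Hence $\Leb_\Delta(Y)\le C/\inf_YJ_{mN}$, and
\[
\int_{\Delta_m}\exp\sum_{j<m}\psi(x_{jN})\,d\Leb_\Delta\le C .
\]
Finitely many boxes foliated by such discs cover $W$. So the same bound holds for the volume of $M$, and also if one starts at any of the times $0,\dots,N-1$. If $\sum_{t<n}\psi(x_t)\ge\eta n$, one of the $N$ sums along arithmetic progressions is at least $\eta n/N-C$. Markov's inequality concludes the proof.
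\end{proof}

\begin{proof}[Proof of Proposition~\ref{gamma}]
Item 1 follows from the first assertion of Lemma~\ref{LD}. Item 2 follows from the second assertion and the Borel--Cantelli lemma, because a forward orbit in $K$ eventually stays in any neighborhood of $\Lambda_g$.

\emph{Item 3.} Given $\eta>0$, take a finite partition $\cP$ of $\Lambda_g$ with $\mu$-null boundaries and diameter less than $r$, such that $\log|\det Dg|_F|$ varies by less than $\eta$ on each atom. For the atoms $Y$ of $\cP_N=\bigvee_{t=0}^Ng^{-t}\cP$, choose positive weights $w_Y\ge\mu(Y)/2$ with sum less than $1$. Consider the step function equal to $\log(w_Y\inf_YJ_N)$ on $Y$. Any continuous function below it is a test. As the boundaries are null, such functions approximate it in $L^1(\mu)$. Therefore
\[
0\ge-H_\mu(\cP_N)+N\int\log|\det Dg|_F|\,d\mu-N\eta-C .
\]
Divide by $N$, and let $N\to\infty$ and then $\eta\to0$.

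\emph{Item 4.} We first construct, for any $\eta>0$, a test $\psi'\le0$ of some order $N'$ with $\int\psi'\,d\mu\ge-\eta N'$. Let $\Theta_N=d\log^+\|(Dg^N|_F)^{-1}\|$. The hypothesis gives $\frac1N\int\Theta_N\,d\mu\to0$.

Take $\rho$ small in terms of $N$, and a flat set $X\subset\Lambda_g$ of diameter at most $\rho$ that contains a point $x$. In exponential charts, project $g^N(X)$ to $F(g^Nx)$ along $H(g^Nx)$. This projection is bi-Lipschitz, by flatness. Its image lies within $o(\rho)$ of the image under $Dg^N|_{F(x)}$ of a ball of radius $C\rho$. So $X$ is covered by at most
\[
C\,|\det Dg^N|_{F(x)}|\,e^{\Theta_N(x)}
\]
sets $Y$ with $\diam g^N(Y)\le\rho$, where $C$ does not depend on $N$ or $\rho$. For small $\rho$, the intermediate iterates have diameter less than $r$, and $\Theta_N$ and $\log J_N$ vary by less than $1$ on $X$. Now cut an arbitrary flat set into a bounded number of pieces of diameter at most $\rho$, and concatenate. It follows that
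\[
\psi'=-\sum_{j<m}\big(\Theta_N\circ g^{jN}+C'\big)-C''
\]
is a test of order $mN$. Here $C'\ge0$ does not depend on $N$, and $C''\ge0$ does not depend on $m$. Choosing $N$ large and then $m$ large gives the required test.

Let $\psi$ be any test, of order $N$. Concatenate $\psi$ and $\psi'$ to tests $\psi_n,\psi'_n$ of a common order $n$. Then $\max(\psi_n,\psi'_n)-\log2$ is a test: use one cover where $\psi_n\ge\psi'_n$ and the other cover elsewhere. Write $\mu_x$ for the ergodic components of $\mu$, and put
\[
a(x)=\frac1N\int\psi\,d\mu_x,\qquad b(x)=\frac1{N'}\int\psi'\,d\mu_x .
\]
Then $\int\max(a,b)\,d\mu\le(\log2)/n$ for arbitrarily large $n$. Since $b\le0$, we have $\max(a,b)\ge a^++b$, and so $\int a^+d\mu\le\eta$. As $\eta$ is arbitrary, $a\le0$ almost everywhere. Apply this to a countable family of tests that defines $\Gamma_i(g)$.
\end{proof}

\section{Random environments and deterministic perturbations}

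We prove Theorem~\ref{shift}. Fix $f$ and $i<k$, and extend the bundles $F_l,H_l$ of $f$ continuously to a neighborhood of $\Lambda_f$. By \emph{thin cones} we mean sufficiently narrow cones around the extended $F_l$. Near $\Lambda_f$ they are invariant under all maps $C^1$-close to $f$. If $P$ is a plane of dimension $\dim F_l$ in the thin cone at $x$, let $\pi_P$ be the projection onto $P$ along $H_l(x)$.

\subsection{The environment}

An \emph{environment} is a family $\omega=(\omega_c)_{c\in\ZZ^D}$ of independent, identically distributed variables. A random function on $\RR^D$ has \emph{finite range} if its germ at $y$ depends only on the $\omega_c$ with $c$ within a fixed distance of $y$.

\begin{Lemma}\label{fields}
There are finitely many smooth vector fields $X_j$ on $M$, and independent smooth random functions $a_j$ on $\RR^D$ of finite range, with the following properties.
\begin{enumerate}
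\item The law of $a_j$ is invariant under all translations, and $\EE\nabla a_j=0$. The function $a_j$ and each of its derivatives are bounded by deterministic constants.
\item Let $Q_j(v)=\EE(\nabla a_j(0)\cdot v)^2$. For $x$ near $\Lambda_f$, and planes $P,P'$ of dimensions $\dim F_i$ and $\dim F_{i+1}$ in the thin cones at $x$,
\[
\sum_j\big(Q_j(\pi_PX_j(x))-Q_j(\pi_{P'}X_j(x))\big)\ge\tfrac12 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\beta$ be a smooth function supported in the ball of radius $R$ about $0$. Take a Poisson process on $\RR^D$, keep the points $p$ with no other point within distance $2R$, and put $a(y)=\sum_p\beta(y-p)$. At most one term is nonzero at any $y$. With $\omega_c$ recording the process in the unit cube at $c$, the function $a$ has finite range and satisfies item 1.

The quadratic form $Q$ of $a$ is a positive multiple of $v\mapsto\int(\nabla\beta\cdot v)^2$. Given $\xi\ne0$, stretch a radial bump in the directions orthogonal to $\xi$ and normalize. In this way $Q$ can be made arbitrarily close to $v\mapsto(\xi\cdot v)^2$.

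At $x\in\Lambda_f$ choose nonzero vectors $u\in E^u(x)$ and $w\in E^c_{i+1}(x)$, and choose $\xi$ with $\xi\cdot u=1$ and $\xi\cdot w=-1$. The vector $X=u+w$ projects to $u$ in $F_i$ and to itself in $F_{i+1}$. So $Q(\pi_PX)-Q(\pi_{P'}X)$ is close to $1$ for $P=F_i(x)$ and $P'=F_{i+1}(x)$. After extending $X$ smoothly, this difference exceeds $1/2$ at nearby points and planes. Cover $\Lambda_f$ by finitely many such neighborhoods and use independent Poisson processes for them. Multiply the vector fields by cutoff functions $\chi_j$ with $\sum\chi_j^2=1$ near $\Lambda_f$.
\end{proof}

Include in $\omega_c$ one more independent variable $v_c$, uniform in the unit ball of $\RR^D$. Put $b(y)=\sum_c\chi(y-c)v_c$, where $\chi$ is a bump function equal to $1$ on $[-1,1]^D$. The law of $b(y)$ has a density bounded uniformly in $y$. Let $p_x$ be the orthogonal projection onto $T_xM$. For a $C^\infty$ approximation $\tilde f$ of $f$ and a small $\delta>0$, define
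\begin{equation}\label{gomega}
g_\omega(x)=\tilde f\Big(\exp_x\Big(\delta s(x)\sum_ja_j(x/\delta)X_j(x)+\delta^2p_xb(x/\delta)\Big)\Big).
\end{equation}
Uniformly in $\omega$, we have $g_\omega=\tilde f+O(\delta)$, $\|D^mg_\omega\|\le C_m\delta^{1-m}$ for $m\ge1$, and
\begin{equation}\label{Dg}
Dg_\omega(x)=D\tilde f(x)\big(I+s(x)\Xi(x)\big)+O(\delta),\qquad \Xi(x)v=\sum_j(\nabla a_j(x/\delta)\cdot v)X_j(x).
\end{equation}
This determines $A$. We take $s_0$ small after fixing the thin cones. Then $g_\omega\in\cU$, and $g_\omega$ preserves the thin cones near $\Lambda_f$.

Let $\Phi$ be a continuous function equal to $\log|\det Df|_{F_{i+1}}|-\log|\det Df|_{F_i}|$ near $\Lambda_f$. Its integral against an invariant measure on $\Lambda_f$ is $\lambda_{i+1}$.

\begin{Proposition}\label{quenched}
Fix $\eta>0$ and a finite set $\Psi$ of tests for $f$, of any levels. If $\tilde f$ is close enough to $f$ and $\delta$ is then small enough, there is $\omega$ such that every Gibbs $u$-state $\nu$ of $g_\omega$ satisfies
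\[
\int\psi\,d\nu\le3\eta\quad(\psi\in\Psi),\qquad \lambda_{i+1}(g_\omega,\nu)\ge\int(\Phi+s^2/5)\,d\nu-3\eta .
\]
\end{Proposition}

Theorem~\ref{shift} follows by letting $\eta\to0$, $\tilde f\to f$ and $\delta\to0$, while $\Psi$ exhausts a countable family of tests that defines all the $\Gamma_l(f)$. It remains to prove Proposition~\ref{quenched}.

\subsection{A new environment at each step}

Let $W$ be a small neighborhood of $\Lambda_f$. Consider an orbit segment $x_0,\dots,x_n$ of a sequence of maps of the form \eqref{gomega}. Let $G$ be the derivative of the composition at $x_0$, and put
\[
\Delta_n=\log|\det G|_{F_{i+1}(x_0)}|-\log|\det G|_{F_i(x_0)}| .
\]
The segment is \emph{$\eta$-bad} if it lies in $W$ and
\[
\sum_{t<n}\psi(x_t)\ge\eta n\ \text{ for some }\psi\in\Psi,\qquad\text{or}\qquad \Delta_n\le\sum_{t<n}(\Phi+s^2/5)(x_t)-\eta n .
\]

\begin{Lemma}\label{annealed}
If $W$ is small and $\tilde f$ is close to $f$, there is $c_0>0$ such that the following holds for small $\delta$ and $n=\lceil c_0\log(1/\delta)\rceil$. Starting from any $x_0$ and using an independent environment at each step, one obtains an $\eta$-bad segment with probability at most $\delta$.
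\end{Lemma}

\begin{proof}
Because of the term containing $b$, the law of $x_1$ has density at most $C\delta^{-2d}$. In the later steps, replace $a_j(x/\delta)$ by $a_j(0)$ in \eqref{gomega}. By translation invariance, the law of the sequence of points does not change. The new random maps are $O(\delta)$-close to $\tilde f$ in the $C^1$ topology, and they are independent of $x_1$. By Lemma~\ref{LD}, the first kind of badness has probability at most $C\delta^{-2d}e^{-cn}$, with $c>0$ independent of $\delta$.

For the second kind we return to the original maps. On a plane in the thin cone around $F_l$, measure volume after projecting to $F_l$ along $H_l$. This changes $\Delta_n$ by a bounded amount. With this convention, at a point of $\Lambda_f$ the Jacobian of $Df$ on every such plane $P$ is $|\det Df|_{F_l}|$. The Jacobian of $I+s\Xi$ on $P$ is $\det(I+s\pi_P\Xi|_P)$. The $\nabla a_j$ are independent and centered, so
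\[
\EE\tr(\pi_P\Xi|_P)=0,\qquad \EE\tr\big((\pi_P\Xi|_P)^2\big)=\sum_jQ_j(\pi_PX_j).
\]
Consequently
\[
\EE\log\det(I+s\pi_P\Xi|_P)=-\frac{s^2}2\sum_jQ_j(\pi_PX_j)+O(s^3).
\]
The images at time $t$ of $F_i(x_0)$ and $F_{i+1}(x_0)$ are determined by the earlier environments. Apply the last formula to these two planes, and use \eqref{Dg} and Lemma~\ref{fields}. As long as the orbit has stayed in $W$, the increment of $\Delta$ at time $t$ has conditional expectation at least
\[
\Phi(x_t)+s(x_t)^2/4-Cs(x_t)^3-\eta/2\ \ge\ \Phi(x_t)+s(x_t)^2/5-\eta/2 .
\]
Here $\eta/2$ absorbs the errors that vanish as $W$ shrinks, $\tilde f\to f$ and $\delta\to0$. We have taken $Cs_0\le1/20$, where this $C$ depends only on the fields of Lemma~\ref{fields} and the thin cones.

The increments are bounded. Azuma's inequality, with the process stopped when it leaves $W$, bounds the probability of the second kind of badness by $Ce^{-cn}$. Now choose $c_0$ large.
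\end{proof}

Fix $W$, $\tilde f$ and $c_0$ in this way, with $\tilde f$ so close to $f$ that for small $\delta$ all the sets $\Lambda_{g_\omega}$ lie in a fixed compact subset of $\Int W$. The constants below do not depend on $\delta$ or $\omega$.

\subsection{Unstable discs and close encounters}

Write $g=g_\omega$. After distances are multiplied by $\delta^{-1}$, the derivatives of $g$ of every order are uniformly bounded, and the cone conditions are unchanged. The usual graph transform and distortion estimates \cite{HPS,BDV} therefore hold with uniform constants in the rescaled metric. They give the first two of the following facts about strong unstable leaves.

\begin{enumerate}
\item[(U1)] For $x\in\Lambda_g$, parametrize the local leaf as a graph over the ball of radius $\delta^2$ in its tangent plane. After rescaling the domain to the unit ball $\mathbb B$, we get a map $\gamma_x:\mathbb B\to M$ with $\|D^m\gamma_x\|\le C_m\delta^{m+1}$ for $m\ge1$.
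\item[(U2)] On unstable balls of radius $\delta$, all backward iterates have uniformly bounded distortion. In particular, the conditional densities of a Gibbs $u$-state vary there by a uniformly bounded factor.
\item[(U3)] On unstable balls of radius at most $2\delta^{1/2}$, the unstable Jacobian varies by a factor at most $\sigma^{1/2}$. The leaf distance $d^u$ there is at most $\sigma^{1/2}$ times the distance in $M$.
\end{enumerate}
Fact (U3) holds because the cones are thin and $s_0$ is small.

Let $m_x$ be the image under $\gamma_x$ of normalized Lebesgue measure on $\mathbb B$. Put $n_0=\lceil2\log(1/\delta)/\log\sigma\rceil$.

\begin{Lemma}\label{collision}
Fix $R>0$. Let $x$ lie in the support of a Gibbs $u$-state of $g$, and let $t\ge n_0$. For every $z\in M$ and $0\le t'<t$,
\[
m_x\{y:d(g^ty,z)\le R\delta\}\le C\delta^{1/4},\qquad m_x\{y:d(g^ty,g^{t'}y)\le R\delta\}\le C\delta^{1/4}.
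\]
\end{Lemma}

\begin{proof}
The leaves involved are contained in $\Lambda_g$. Let $Y$ be the image under $g^t$ of either of the two sets. Two points $y,y'\in Y$ with $d^u(y,y')\le\delta^{1/2}$ satisfy $d^u(y,y')\le C\delta$. In the first case this is immediate from (U3). In the second case it follows from
\[
\sigma^{-1/2}d^u(y,y')\le d(y,y')\le2R\delta+\sigma^{-(t-t')}d^u(y,y').
\]
Take a maximal $\delta^{1/2}$-separated subset of $Y$ for $d^u$. The unstable balls $b_j$ of radius $C\delta$ around its points cover $Y$. The concentric balls $B_j$ of radius $\delta^{1/2}/2$ are disjoint, and their images under $g^{-t}$ lie in the unstable ball of radius $C\delta^2$ around $x$.

The backward iterates of $B_j$ have diameter at most $\delta$ after $\lceil\log(\delta^{-1/2})/\log\sigma\rceil$ steps. By (U3) for these steps and (U2) for the others, the distortion of $g^{-t}$ on $B_j$ is at most $C\delta^{-1/4}$. Since $\dim E^u\ge1$, the relative volume of $b_j$ in $B_j$ is at most $C\delta^{1/2}$. So the relative volume of $g^{-t}b_j$ in $g^{-t}B_j$ is at most $C\delta^{1/4}$. Sum over $j$.
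\end{proof}

\subsection{A single environment for all steps}

\begin{proof}[Proof of Proposition~\ref{quenched}]
Call a point \emph{$\eta$-bad for $\omega$} if its $g_\omega$-orbit from time $n_0$ to time $n_0+n$ is $\eta$-bad. Call a tuple $(y_1,\dots,y_q)$ \emph{$R$-separated} if
\[
d(g_\omega^ty_a,g_\omega^{t'}y_{a'})>R\delta\quad\text{for}\quad n_0\le t\le n_0+n,\quad 0\le t'\le n_0+n,\quad (a,t)\ne(a',t').
\]
By the finite range property, we can fix $R$ such that the germs of $g_\omega$ at points more than $R\delta$ apart depend on disjoint sets of variables $\omega_c$.

\begin{Claim}
For any fixed tuple $(y_1,\dots,y_q)$, the probability that it is $R$-separated and that all its points are $\eta$-bad is at most $\delta^q$.
\end{Claim}

First reveal the variables needed for the first $n_0$ steps of all $q$ orbits. Then follow the orbits for $n$ further steps, one orbit after another, revealing variables as they are needed. If a step needs a variable that has already been revealed, the tuple is not $R$-separated. In that case use a new independent environment for this step and for each later one. Conditionally on all that precedes it, each of the $q$ resulting segments has the law of Lemma~\ref{annealed}. On the event that the tuple is $R$-separated, these segments are the true ones. This proves the claim.

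\smallskip
\emph{A net of discs.} The Lipschitz constant of $g_\omega$ is bounded, and $n_0+n=O(\log(1/\delta))$. So there is an integer $m$, independent of $\delta$, such that the orbits of two $\delta^m$-close points stay $\delta^3$-close up to time $n_0+n$.

Take the Taylor polynomial of $\gamma_x$ of degree $m-1$, round its coefficients to multiples of $\delta^{m+1}$, and project to $M$. By (U1), the resulting map is $\delta^m$-close to $\gamma_x$. All the maps obtained in this way belong to a family $\cP$ of maps $\mathbb B\to M$ that does not depend on $\omega$ and has at most $\delta^{-c_1}$ elements, for a constant $c_1$.

Fix an integer $q\ge c_1+1$. For $p\in\cP$, let $E_p(\omega)$ be the set of $(z_1,\dots,z_q)\in\mathbb B^q$ such that the points $p(z_a)$ are $R$-separated and all $\eta$-bad. By the claim and Fubini's theorem, the sum over $p$ of the normalized volumes of the sets $E_p(\omega)$ has expectation at most $\delta^{q-c_1}\le\delta$. Choose $\omega$ for which this sum is at most $\delta$, and let $g=g_\omega$.

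\smallskip
\emph{Passing to the true unstable discs.} Let $\nu$ be a Gibbs $u$-state of $g$, and let $Z$ be the set of $2\eta$-bad points of $\Lambda_g$. Take $x\in\supp\nu$ and $p\in\cP$ that is $\delta^m$-close to $\gamma_x$. The orbits of $\gamma_x(z)$ and $p(z)$ stay $\delta^3$-close, and the derivatives along them stay $O(\delta^2)$-close. By domination, the images of the initial planes stay close too. Hence their values of $\Delta_n$, and their Birkhoff sums, differ by $o(n)$.

It follows that if the points $\gamma_x(z_a)$ lie in $Z$ and are $2R$-separated, then $(z_1,\dots,z_q)\in E_p(\omega)$. Lemma~\ref{collision} bounds the measure of the tuples that are not $2R$-separated. We obtain
\[
m_x(Z)^q\le\delta+Cq^2(n_0+n+1)^2\delta^{1/4}.
\]
As $q$ is fixed, $m_x(Z)\to0$ as $\delta\to0$, uniformly in $\nu$ and $x$.

We also have $\nu(Z)\le C\sup_{x\in\supp\nu}m_x(Z)$. To see this, take a measurable partition subordinate to the strong unstable leaves and replace it by a high forward iterate. Then, outside a set of arbitrarily small measure, the atom of a point contains the unstable $\delta$-ball around it. In each atom, cover such points with bounded multiplicity by discs $\gamma_x(\mathbb B)$, and apply (U2). Thus $\nu(Z)\to0$.

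Finally, we integrate against $\nu$ the inequalities that hold outside $Z$. The Birkhoff averages and $\Delta_n/n$ are uniformly bounded. The Jacobians of $g^n$ on two planes of the same cone differ by a bounded factor, so $\int\Delta_n\,d\nu=n\lambda_{i+1}(g,\nu)+O(1)$. By invariance of $\nu$,
\[
\int\psi\,d\nu\le2\eta+o(1),\qquad \lambda_{i+1}(g,\nu)\ge\int(\Phi+s^2/5)\,d\nu-2\eta-o(1).\qedhere
\]
\end{proof}

\section{Pesin blocks and basins}

It remains to prove Lemma~\ref{block} and Proposition~\ref{trap}.

\subsection{Approximation of blocks}

\begin{proof}[Proof of Lemma~\ref{block}]
Fix $\eta>0$ and put $u_g=(\theta-S^g_p\varphi/p)^+$. By the ergodic theorem, $\int u_f\,d\mu<\eta\theta/2$ for some large $p$. Take $N\ge4p\|\varphi\|_\infty/\theta$. For $m>N$, the sums $S^g_m\varphi$ and $S^g_m(S^g_p\varphi/p)$ differ by less than $\theta m/2$. So $S^g_m\varphi\le0$ implies $S^g_mu_g>\theta m/2$. The maximal ergodic inequality gives
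\begin{equation}\label{tail}
\limsup_n\nu_n\{x:\ S^{g_n}_m\varphi(x)\le0\text{ for some }m>N\}\le\frac2\theta\int u_f\,d\mu<\eta .
\end{equation}
The conditions $x\in V$ and $S_m^g\varphi(x)>-L$ for $m\le N$ are open in $(g,x)$. Therefore
\[
\liminf_n\nu_n\big(V\cap\cB(g_n,\varphi,L)\big)\ge\mu\big(V\cap\cB(f,\varphi,L)\big)-\eta,
\]
which proves item 1.

For item 2, replace $\nu_n$ by the empirical measures of $x$, and apply the maximal inequality for finite sequences to $u_f(f^tx)$. The same computation shows that the times required in the definition of a caught point have positive upper density.
\end{proof}

Applying \eqref{tail} to a map and to its inverse gives a two-sided version of item 1. It holds for the sets $V\cap\cB(g,\varphi,L)\cap\cB(g^{-1},\varphi',L)$, provided that $\varphi'$ satisfies the same hypothesis as $\varphi$.

\subsection{The Hopf argument}

\begin{proof}[Proof of Proposition~\ref{trap}]
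Choose a continuous $\varphi'$ with $\varphi'<-\phi^f_{i+1}$ on $\Lambda_f$ and $\int\varphi'\,d\mu>0$. Write
\[
\cB^u_g=\cB(g,\varphi,L),\qquad \cB^s_g=\cB(g^{-1},\varphi',L),
\]
with $L$ so large that $\mu(\cB^u_f\cap\cB^s_f)>0$.

Consider maps $g$ near $f$ and orbits in a small neighborhood $W$ of $\Lambda_f$. The strict inequalities on $\varphi$ and $\varphi'$, together with domination, show that the block conditions give uniform exponential contraction. It is backward contraction in thin cones around $F_i$, and forward contraction along $H_i$. The standard theory of hyperbolic times (\cite[Section 2]{ABV}, \cite[Section 8]{ABC}) yields constants $\rho>0$ and $C_0\ge1$, uniform for $g$ near $f$, with the following properties.
\begin{enumerate}
\item[(a)] Points of $\cB^u_g$ (respectively $\cB^s_g$) with orbit in $W$ have unstable (respectively stable) discs of radius $2\rho$, tangent to thin cones around $F_i$ (respectively $H_i$).
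\item[(b)] Let $\Delta$ be a smooth disc of dimension $\dim F_i$ tangent to the thin cone. Let $x$ be an interior point of $\Delta$ with forward orbit in $W$. Suppose that $n$ is large and $S^g_m\varphi(g^nx)>-L$ for all $m\le n$. Then $g^n$ maps a neighborhood of $x$ in $\Delta$ onto a disc of radius $3C_0\rho$ centered at $g^nx$. On this disc the maps $g^{-m}$, $m\le n$, are $C_0$-Lipschitz and contract exponentially. If $g$ is $C^2$, the distortion of $g^{-n}$ there is bounded independently of $x$ and $n$.
\end{enumerate}
Choose a ball $V\subset W$, of radius much smaller than $\rho$, with $\mu(V\cap\cB^u_f\cap\cB^s_f)>0$. Then $\mu$ meets $T=(V,\varphi,L)$.

Let $g$ be $C^2$ and close to $f$. The measure $\mu_g$ is hyperbolic with unstable bundle $F_i$. By the two-sided version of Lemma~\ref{block}, it gives positive mass to $V\cap\cB^u_g\cap\cB^s_g$. Since it is SRB, one of its unstable discs contains a set of positive volume of points that lie in $V\cap\cB^s_g$ and in the basin of $\mu_g$.

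The stable discs of these points lie in the basin. They cross every disc of radius $\rho$ that is centered in $V$ and tangent to the thin cone around $F_i$. The stable holonomy is absolutely continuous \cite[Chapter 8]{BP}. Its Jacobian is bounded uniformly over these transversals, because contraction and domination are uniform along the stable discs. Hence there is $\kappa=\kappa(g)>0$ such that
\begin{equation}\label{kappa}
\text{every such disc meets the basin of $\mu_g$ in a set of volume at least $\kappa$.}
\end{equation}

\emph{Item 1.} Suppose that the caught points with forward orbit in $K$ that lie outside the basin of $\mu_g$ have positive volume. After iterating and applying Fubini's theorem, we find a disc $\Delta$ as in (b) and a compact set $Y$ of such points in its interior, with $\Leb_\Delta(Y)>0$ and with forward orbits in $W$.

Let $O$ be any neighborhood of $Y$ in $\Delta$. Each $x\in Y$ has arbitrarily large times $n$ as in (b) with $g^nx\in V$. Choose one for which the preimage $\Delta_x$ of the disc of radius $\rho$ lies in $O$. Going through these times in increasing order, select a maximal disjoint family of sets $\Delta_x$.

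If a set of time $n'\ge n$ meets a selected set of time $n$, its image under $g^n$ has diameter at most $2C_0\rho$. So it is contained in the preimage of the selected disc enlarged to radius $3C_0\rho$. These enlarged preimages therefore cover $Y$. By bounded distortion, the selected sets have total volume at least $c\Leb_\Delta(Y)$, with $c>0$ independent of $O$.

By \eqref{kappa} and bounded distortion, a fixed proportion of each selected set lies in the basin of $\mu_g$, and hence in $O\setminus Y$. This is impossible when $\Leb_\Delta(O\setminus Y)$ is small. So $T$ is effective for $g$.

\smallskip
\emph{Item 2.} We use two published facts.
\begin{itemize}
\item A hyperbolic ergodic measure whose stable--unstable splitting is dominated is a limit of periodic orbits of the same index, both weakly and in the Hausdorff topology of supports. These orbits are homoclinically related, and their homoclinic class contains the support of the measure \cite[Proposition 1.4]{Cro}.
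\item For generic $f$, periodic orbits of the same index in the same class are homoclinically related \cite{BC,ABCDW}.
\end{itemize}
Let $\mu$ and $\mu'$ be persistent of level $i$ and supported in one class. Carry out the construction above for each of them, obtaining balls $V$ and $V'$. By the first fact and the two-sided version of Lemma~\ref{block}, this class contains periodic points $p\in V$ and $p'\in V'$, of unstable index $\dim F_i$, that lie in the respective two-sided blocks. They have invariant discs as in (a). By the second fact their orbits are homoclinically related, and this persists for $g$ near $f$.

Let $g$ be $C^2$ and close to $f$. The unstable disc of a $\mu'_g$-typical point of the block in $V'$ crosses the stable disc of the continuation of $p'$. By the inclination lemma, its iterates accumulate in the $C^1$ topology on the unstable disc of the continuation of $p$. By \eqref{kappa}, it meets the basin of $\mu_g$ in a set of positive volume. But Lebesgue almost all of its points lie in the basin of $\mu'_g$. Thus $\mu_g=\mu'_g$. Letting $g\to f$ gives $\mu=\mu'$.
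\end{proof}

\end{document}
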